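\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bb}{\mathsf b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Loop equations and the spectral gap]{Loop equations in random hyperbolic geometry\\ and the law of the spectral gap}
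\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting law of the spectral gap $\lambda_1$ of a Weil--Petersson random hyperbolic surface of large genus $g$. The variable $(\pi^2g)^{2/3}(\frac14-\lambda_1)$ converges to the Tracy--Widom distribution of the Gaussian orthogonal ensemble. In particular, about $83\%$ of the surfaces of large genus satisfy $\lambda_1>\frac14$.

The proof rests on integration by parts on the moduli space. We first use it to obtain a local law for the resolvent of the Laplacian, which gives $\lambda_1\ge\frac14-g^{-2/3+\epsilon}$ with high probability. We then show that the eigenvalues near $\frac14$ satisfy the loop equations which, by a theorem of Bourgade and Huang, characterize the Airy point process.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the bottom of the Laplace spectrum of a random hyperbolic surface of large genus. The non-trivial spectrum is known to start near $1/4$, and we identify the scale and the law of its fluctuations. Rather than expanding averages over closed geodesics, we study the response of the resolvent to a deformation of the metric.

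\subsection{The spectral gap of a random hyperbolic surface}

Let $\mathcal M_g$ be the moduli space of closed hyperbolic surfaces of genus $g$, and $\PP$ its Weil--Petersson probability measure. The eigenvalues of the Laplacian $\Delta$ on $X\in\mathcal M_g$ are denoted by $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$

Huber \cite{Hub} showed that $\lambda_1\le\frac14+o(1)$ as $g\to\infty$, and Hide--Magee \cite{HM} constructed surfaces with $\lambda_1\to\frac14$. For random surfaces, a first uniform gap is due to Mirzakhani \cite{Mir}. Wu--Xue \cite{WX} and Lipnowski--Wright \cite{LW} raised it to $\frac3{16}-\epsilon$. Anantharaman and Monk \cite{AM1,AM2} then proved that $\PP(\lambda_1\ge\frac14-\epsilon)\to1$ for all $\epsilon>0$.

The strongest bound available so far is that of Hide--Macera--Thomas \cite{HMT}: with probability tending to one, $\lambda_1\ge\frac14-O(g^{-c})$ for an unspecified $c>0$. See \cite{Hua,HHMTWZ} for surfaces with cusps. It is conjectured in \cite[Section 1]{HMT} that the right exponent is $2/3$ and that the fluctuations follow the Tracy--Widom law. Huang--McKenzie--Yau \cite{HMY} proved the corresponding statement for regular graphs. The existence of closed surfaces of arbitrarily large genus with $\lambda_1\ge\frac14$ is also stated in \cite{HMT} as an open problem.

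\subsection{Statement of the main results}

Let $\mathfrak A_1>\mathfrak A_2>\dots$ be the $\mathrm{Airy}_1$ point process, the edge limit of the Gaussian orthogonal ensemble. The distribution function of $\mathfrak A_1$ is the Tracy--Widom function $F_1$ \cite{TW}.

\begin{thm}\label{t:main}
For every fixed $k\ge1$, as $g\to\infty$,
\[
\Big((\pi^2g)^{2/3}\big(\tfrac14-\lambda_j\big)\Big)_{1\le j\le k}\longrightarrow(\mathfrak A_j)_{1\le j\le k}\qquad\text{in distribution.}
\]
\end{thm}

\begin{cor}
We have $\PP(\lambda_1>\frac14)\to F_1(0)\approx0.83$. In particular, every sufficiently large genus contains a closed hyperbolic surface with $\lambda_1>\frac14$.
\end{cor}

Most of the work goes into the following intermediate result, whose exponent is optimal by Theorem \ref{t:main}.

\begin{thm}\label{t:rigid}
For every $\epsilon>0$, $\ \PP(\lambda_1\ge\frac14-g^{-2/3+\epsilon})\to1$ as $g\to\infty$.
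\end{thm}

\subsection{Loop equations}

Consider functions of the form
\[
H(\xi)=b+\sum_j\Big(\frac1{\mu_j-\xi}-\frac{\mu_j}{1+\mu_j^2}\Big),\qquad b,\mu_j\in\mathbb R,\quad\sum_j\frac1{1+\mu_j^2}<\infty .
\]
For non-real $\xi_1,\dots,\xi_q$, put
\begin{multline*}
\mathcal L_H(\xi_1,\dots,\xi_q)=\big(H'(\xi_1)+H(\xi_1)^2-\xi_1\big)\prod_{j\ge2}H(\xi_j)\\
+2\sum_{j\ge2}\partial_{\xi_j}\frac{H(\xi_1)-H(\xi_j)}{\xi_1-\xi_j}\prod_{i\ge2,\ i\ne j}H(\xi_i).
\end{multline*}
We use the following case of a recent theorem.

\begin{thm}[Bourgade--Huang {\cite[Theorem 1.12]{BH}}, $\beta=1$]\label{t:BH}
Let $H_n$ be random functions of this form. Let $\Omega_n$ be events of probability tending to one such that $\mathbf 1_{\Omega_n}H_n(\xi)$ has moments of all orders. Assume that $\EE[\mathbf 1_{\Omega_n}\mathcal L_{H_n}(\xi_1,\dots,\xi_q)]\to0$ for every $q\ge1$, uniformly for the $\xi_j$ in compact subsets of $\mathbb C\setminus\mathbb R$. Then the point process $\sum_j\delta_{\mu_j}$ converges in distribution, for the vague topology, to the $\mathrm{Airy}_1$ process.
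\end{thm}

\begin{rem}
The preprint \cite{BH} is only used in the last step, Section \ref{s:end}. Theorem \ref{t:rigid} and the loop equations (Proposition \ref{p:loop}) are independent of it. Neither theorem relies on the earlier near-optimal spectral gap results.
\end{rem}

\subsection{Vector fields on the moduli space}

Our basic tool is the identity $\EE[\Psi\dv\Xi]=-\EE[\partial_\Xi\Psi]$, for a vector field $\Xi$ and a function $\Psi$ on $\mathcal M_g$. It shows that an event is very unlikely if some vector field expands volume much faster than it moves the quantities defining the event.

In Section \ref{s:ibp} we build vector fields from the resolvent and compute their divergence. In Section \ref{s:law} we apply them to three measures of the difference between the resolvents of $X$ and of the hyperbolic plane: a supremum, a mean square and a trace. Each of the three estimates uses the others, and they are closed together by a continuity argument. In Section \ref{s:micro} the same vector fields yield a Wick formula at the scale $g^{-2/3}$, and then the loop equations.

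Several ideas come from earlier work. The continuity argument and the deduction of rigidity from a local law follow the pattern of \cite{EYY}. Integration by parts is used to prove local laws in \cite{HKR}. Our vector fields play the role of the local resampling of regular graphs in \cite{BHY,HMY}, and microscopic loop equations are central to \cite{HMY}. The moment bound in Section \ref{s:end} follows \cite{BMP}. The variational calculus is in the tradition of \cite{Wol,TZ,Tro}. The need to discard tangles goes back to \cite{Fri}, and to \cite{MT,LW,AM1} for surfaces.

\section{Preliminaries}

\subsection{Notations}

We write $X=\Gamma\backslash\HH$. Its area is $N=4\pi(g-1)$, always assumed large, and $(u_j)$ is a real orthonormal basis of eigenfunctions. Objects on $X$ are identified with their lifts. The norms $\|\cdot\|_q$ are taken on $X$ or $X\times X$, for the area measure. For a function $f$ on $\HH^m$ invariant under the diagonal action of $\Gamma$, we set
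\[
\Av f=\frac1N\int_{\Gamma\backslash\HH^m}f .
\]

For a kernel $F$ we write $F_x=F(x,\cdot)$. A function $k$ on $[0,\infty)$ also denotes the radial kernel $k(d(x,y))$ and the associated convolution operator. Such operators commute. We let $\mathsf S$ be the kernel $e^{-5d/4}$, and $\mathsf A$ the mean over the annulus
\[
S(x)=\{w\in\HH:\ R\le d(x,w)\le R+1\},
\]
where $R\le\log N$ is a large parameter.

We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$, and $a\lessapprox b$ or $a=\tO(b)$ if $|a|\le C(\log N)^Cb$. These constants, and the exponent $c>0$ in $N^{-c}$, may depend on the parameter $\epsilon$ fixed later. The constants $C$ in expressions such as $e^{CR}$, $e^{CL}$ and $N^{C\epsilon}$ are absolute. Elliptic regularity is always applied on balls of fixed radius in $\HH$, so its constants are uniform.

\subsection{The resolvent of the hyperbolic plane}

We write $z=s(1-s)$ and $\zeta=s-\frac12$. For $\re\zeta>0$, let $G=G(z)$ be the kernel of $(\Delta-z)^{-1}$ on $X$. The resolvent kernel of $\HH$ and the spherical function are
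\[
G^0(r)=\tfrac1{2\pi}Q_{s-1}(\cosh r),\qquad\varphi(r)=P_{s-1}(\cosh r).
\]

The following classical facts hold uniformly for $\re\zeta\ge0$ and $|\zeta|\le1.02$. For $r\ge1$, $G^0$ and its derivatives in $r$ are $O(e^{-r\re s})$. At $r=0$ the singularity is logarithmic. A derivative in $s$ costs a factor $1+r$ and produces a $C^1$ kernel. We have $|\varphi|+|\varphi'|\lesssim(1+r)e^{(\re s-1)r}$. Near $s=\frac12$,
\begin{equation}\label{e:sheet}
G^0|_{1-s}=G^0+\kappa\varphi,\quad\kappa=\tfrac12\tan\pi\zeta,\qquad
G^0=G^0|_{1/2}-\tfrac\pi4\zeta\,\varphi|_{1/2}+O(|\zeta|^2).
\end{equation}

The mean $\bar f(r)$ of a function over the circle of radius $r$ about $x$ satisfies, with $d=d(x,w)$,
\begin{equation}\label{e:volt}
\bar f(r)=f(x)\varphi(r)+\int_{d<r}\big(G^0(r)\varphi(d)-G^0(d)\varphi(r)\big)(\Delta-z)f(w)\,dw .
\end{equation}
Finally, by the law of cosines, the mean of $e^{-\sigma d(\cdot,y)}$ over that circle is
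\begin{equation}\label{e:circle}
O\big(e^{(\sigma-1)r-\sigma d(x,y)}\big)\ \text{ if }\sigma>\tfrac12,\qquad
O\big((1+r)e^{-r/2-d(x,y)/2}\big)\ \text{ if }\sigma=\tfrac12 .
\end{equation}

\subsection{A set of typical surfaces}

Let $\ell_1\le\ell_2\le\dots$ be the lengths of the primitive closed geodesics. Let $\mathsf t$ be the supremum of the $r$ such that, for every $x\in\HH$, the set $\{\gamma\in\Gamma:d(x,\gamma x)<r\}$ lies in a cyclic group. We use four known facts.
\begin{itemize}
\item There is a $\delta>0$ with $\PP(\lambda_1\ge\delta)\to1$ \cite[Theorem 4.8]{Mir}.
\item $\PP(\ell_1\le t)\lesssim t^2$ for small $t$ \cite[Theorem 4.2]{Mir}.
\item $\PP(\mathsf t\ge\frac15\log N)\to1$. Indeed, by \cite{MT}, $X$ is $\frac12\log g$-tangle-free with probability tending to one. All loops of length less than $\frac14\log g$ at a point are then powers of the shortest one.
\item For fixed $K$ and $r\le3K\log N$, $\ \EE\,\#\{j:\ell_j\le r\}\lesssim e^r$. This is the order zero case of \cite[Theorem 6.3]{AM1}; see also \cite{WX}.
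\end{itemize}
Let $K\ge1$ be the absolute constant of Lemma \ref{l:geo}(i) below, and put
\[
Y_0=\max\Big\{\frac\delta{\lambda_1},\ \frac1{\ell_1\log N},\ \frac{\log N}{5\,\mathsf t},\ \max_{j\le N^{2K}}\frac{j\,e^{-\ell_j}}{(\log N)^2}\Big\}.
\]
By these facts, and Markov's inequality at each integer $r\le3K\log N$,
\begin{equation}\label{e:typ}
\PP(Y_0\le1)\to1 .
\end{equation}
The set $\{Y_0\le2\}$ is compact by Mumford's criterion.

\begin{lem}\label{l:geo}
Assume $Y_0\le2$.
\begin{enumerate}[(i)]
\item The number of $\gamma$ with $d(x,\gamma y)\le r$ is $\tO(1)$ for $r\le\frac1{25}\log N$. It is $\tO(e^r)$ for all $r$, and $O(e^r/N)$ for $r\ge K\log N$.
\item Let $\omega_1$ be a finite radial measure and $\omega_2\ge0$ a radial function. Let $\omega_2^*$ be the supremum of $\omega_2$ over unit neighbourhoods. Then
\[
\Av\Big[\omega_1(u,w)\sum_{\gamma\ne1}\omega_2(u,\gamma w)\Big]\lessapprox\frac1N\int_\HH\omega_1\int_\HH\omega_2^* .
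\]
If $\omega_1$ is a function, the star may be put on $\omega_1$ instead.
\item For all $x$ and $\gamma\ne1$, $\ \int_{S(x)}e^{-d(w,\gamma w)/2}dw\lessapprox1$.
\item There is an absolute $c_0>0$ with the following property. Let $\Omega$ be a function on $\mathrm{PSL}_2(\mathbb R)$ with $|\Omega(h)|\le\omega(d(o,ho))$. Then $f\mapsto\int\Omega(h)f(\cdot\,h)\,dh$ has norm $O(\int_\HH\omega e^{-c_0d})$ on the functions of mean zero in $L^2(\Gamma\backslash\mathrm{PSL}_2(\mathbb R))$. In particular, for $f$ on $X$ and $q\ge2$,
\[
\|\mathsf Af\|_q\lesssim e^{-c_0R/q}\|f\|_q+N^{1/q}|\Av f| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Two of the elements counted differ by one that moves $x$ by at most $2r$. For $r\le\frac1{25}\log N$ such elements lie in a cyclic group, whose generator has length at least $1/(2\log N)$. The second bound follows by covering with unit balls. For the third, majorize the indicator of the ball by that of a slightly larger ball convolved with a smooth bump, and expand in eigenfunctions. The constant eigenfunction gives $O(e^r/N)$. The others give $\tO(e^{(1-c')r})$ with $c'=c'(\delta)$, and we take $K=2/c'$.

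(ii) The left side equals $N^{-1}\int_X\sum_{\gamma\ne1}(\omega_1*\omega_2)(w,\gamma w)\,dw$, and $(\omega_1*\omega_2)^*\le\omega_1*\omega_2^*$. So it suffices to show that
\[
\int_X\#\{\gamma\ne1:d(w,\gamma w)\le r\}\,dw\lessapprox e^r .
\]
For $r\ge K\log N$ this follows from (i). Otherwise we unfold by conjugacy classes. The $m$-th power of a primitive geodesic of length $\ell$ contributes at most $2\ell\sinh(r/2)/\sinh(m\ell/2)$, and nothing if $m\ell>r$. We sum using $\#\{j:\ell_j\le r'\}\lessapprox e^{r'}$ for $r'\le r$.

(iii) Use Fermi coordinates $(t,u)$ about the axis of $\gamma$, whose length is $\ell_\gamma$. Then $\sinh\frac{d(w,\gamma w)}2=\sinh\frac{\ell_\gamma}2\cosh t$ and $dw=\cosh t\,dt\,du$. The annulus meets each curve $\{t=\mathrm{const}\}$ in a set of $u$-measure $O(1)$, and only for $t$ in an interval of length $2R+2$.

(iv) Since $\lambda_1\ge\delta/2$, the matrix coefficients between unit eigenvectors of the rotation group, of mean zero, are uniformly $O(e^{-c_0d})$ \cite{CHH}. By Parseval's identity, the mean square of $\langle f(\cdot\,h),f'\rangle$ over the $h$ with $d(o,ho)=d$ is $O(e^{-2c_0d}\|f\|^2\|f'\|^2)$. The first claim follows by Cauchy--Schwarz, and the second by interpolation with $L^\infty$.
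\end{proof}

\section{Integration by parts on the moduli space}\label{s:ibp}

In this section we introduce the vector fields used in the article and compute their divergence. Its main part is a quantity attached to the hyperbolic plane, which we evaluate in Section \ref{s:plane}.

\subsection{Deformations of the metric}

The tangent space to $\mathcal M_g$ at $X$ is the space $\mathcal Q(X)$ of fields of symmetric, trace-free, divergence-free endomorphisms. The product $\int_X\mathrm{tr}(AA')$ is a constant multiple of the Weil--Petersson metric \cite{Tro}. We let $\partial_A$ be the derivative along a curve of hyperbolic metrics on a fixed surface, with velocity $2\langle A\,\cdot,\cdot\rangle$. We extend it complex-linearly in $A$.

The area form is stationary under $\partial_A$, and
\begin{equation}\label{e:var}
\partial_Ad(x,y)=\int_{[x,y]}A,\qquad\partial_AG(x,y)=[G_x,G_y]_A,\qquad[f,f']_A:=2\int\langle A\nabla f,\nabla f'\rangle .
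\end{equation}
In the first integral $A$ is evaluated on the unit tangent vector. The last integral is over $X$ if $A,f,f'$ are all $\Gamma$-invariant, and over $\HH$ otherwise. Since $A$ is the real part of a holomorphic quadratic differential, $A$ and $\nabla A$ are controlled by local $L^1$ norms of $A$. In particular $\|A\|_\infty\lessapprox\|A\|_2$ when $Y_0\le2$.

For a symmetric endomorphism $v$ at $w\in\HH$, define the \emph{Bergman field}
\[
\bb_{w,v}(w')=\frac3{4\pi}\cosh^{-4}\frac{d(w,w')}2\times(\text{parallel transport of the trace-free part of }v).
\]
It is divergence-free and of size $e^{-2d}|v|$. Let $\bb^\Gamma_{w,v}$ be the sum of its $\Gamma$-translates. The classical reproducing formula for quadratic differentials says that $A=\int_\HH\bb_{w,A(w)}dw$, and that
\[
\bb^\Gamma_{w,v}=\sum_i\langle A_i(w),v\rangle A_i
\]
for any orthonormal basis $(A_i)$ of $\mathcal Q(X)$. Hence the orthogonal projection $\Pi$ onto $\mathcal Q(X)$ is uniformly bounded on every $L^q$. The density $B=\sum_i|A_i|^2$ satisfies
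\begin{equation}\label{e:B}
|B(w)-\tfrac3{2\pi}|+|\nabla B(w)|\lesssim\sum_{\gamma\ne1}e^{-2d(w,\gamma w)} .
\end{equation}

A Bergman field $\bb$ is an infinitesimal deformation of $\HH$ through hyperbolic metrics. The resolvent identity on $\HH$ therefore gives
\begin{equation}\label{e:xray}
[G^0_x,G^0_y]_\bb=(G^0)'(d(x,y))\int_{[x,y]}\bb .
\end{equation}
This holds for $\re s>\frac12$, and by analytic continuation for $\re s>0$.

We write $\nabla_0^2$ for the trace-free Hessian. In curvature $-1$ it satisfies
\begin{equation}\label{e:boch}
\dv\nabla_0^2u=-\tfrac12\nabla(\Delta+2)u .
\end{equation}

\subsection{The divergence formula}

\begin{nota}
Let $k$ be a smooth, compactly supported radial kernel. For $x\in\HH$ we set $\bb_w=\bb_{w,\nabla^2k_x(w)}$, leaving $x$ implicit, and
\[
\Xi_x[f]=\int_\HH f(w)\,\bb_w^\Gamma\,dw,\qquad\Xi^0_x[f]=\int_\HH f(w)\,\bb_w\,dw .
\]
Thus $\Xi_x[f]\in\mathcal Q(X)\otimes\mathbb C$ is the image under $\Pi$ of the periodization of $f\nabla_0^2k_x$.
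\end{nota}

\begin{prp}\label{p:div}
Let $\phi,\Theta$ be kernels defined from the metric of $X$. Consider the vector field $\Xi=\iint\Theta(x,y)\,\Xi_x[\phi_y]\,dx\,dy$, where the integral is over $X\times X$, over $\Gamma\backslash\HH^2$, or over the diagonal. Then
\[
\dv\Xi=\iint\Big(\Theta(x,y)\,\mathsf d(x,y)+\partial_{\Xi_x[\phi_y]}\Theta(x,y)\Big)dx\,dy,
\]
where
\begin{multline}\label{e:d}
\mathsf d(x,y)=\int_\HH\partial_{\bb_w^\Gamma}\phi(w,y)\,dw+\int_\HH\partial_{\bb^\Gamma_{w,\nabla^2\phi_y(w)}}k_x(w)\,dw\\
+\int_\HH\big\langle\big(B+\nabla_0^2(\Delta+2)^{-1}B\big)\nabla\phi_y,\nabla k_x\big\rangle .
\end{multline}
\end{prp}

All the vector fields used below are $C^1$, since resolvents and distances depend smoothly on the metric. After an integration by parts, the second term of \eqref{e:d} involves only one derivative of $\phi_y$.

\begin{proof}
The Levi-Civita connection is $(A,A')\mapsto\Pi(\partial_AA')$. It is metric because the area form is stationary. It is torsion-free because the Lie bracket of two horizontal fields is represented by $\partial_AA'-\partial_{A'}A+2(AA'-A'A)$, and $\Pi$ kills the antisymmetric last term.

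Choose an orthonormal frame $(A_i)$ that is parallel at $X$. Then $\dv\Xi=\sum_i\partial_{A_i}\langle\Xi,A_i\rangle$, and
\[
\langle\Xi_x[f],A_i\rangle=\int f\,\langle A_i,\nabla^2k_x\rangle=-\int\langle A_i\nabla f,\nabla k_x\rangle .
\]
Differentiating $\Theta$, $\phi$ and $k_x$ gives the term $\partial\Theta$ and the first two terms of \eqref{e:d}.

The gradient varies by $\partial_A\nabla=-2A\nabla$, and $2A_i^2=|A_i|^2\,\mathrm{Id}$. This gives the term $B$. Finally, $\dot A_i=\partial_{A_i}A_i$ is symmetric, trace-free and orthogonal to $\mathcal Q(X)$. Differentiating $\dv A_i=0$ gives $\dv\dot A_i=\frac12\nabla|A_i|^2$. By \eqref{e:boch}, $\dot A_i=-\nabla_0^2(\Delta+2)^{-1}|A_i|^2$, which gives the last term.
\end{proof}

\subsection{Volume-expanding vector fields}

For a compactly supported Lipschitz function $\Psi$ on $\mathcal M_g$, the divergence theorem reads
\begin{equation}\label{e:ibp}
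\EE[\Psi\dv\Xi]=-\EE[\partial_\Xi\Psi].
\end{equation}

\begin{lem}\label{l:expand}
Let $Y$ be a function on $\mathcal M_g$ which is Lipschitz near the compact set $\{Y\le2\}$, and let $\Xi$ be a real $C^1$ vector field. Assume that, almost everywhere on $\{Y<2\}$,
\[
N^{-C}\le\dv\Xi\le N^C\qquad\text{and}\qquad|\partial_\Xi Y|\le N^{-c}\dv\Xi .
\]
Then $\PP(Y\le\frac32)=O(N^{-b})$ for every $b$.
\end{lem}

\begin{proof}
Put $I_m=\EE[\mathbf 1_{Y<2}(2-Y)^m\dv\Xi]$. By \eqref{e:ibp}, $I_m\le mN^{-c}I_{m-1}$. Hence $\PP(Y\le\frac32)\le2^mN^CI_m\le2^mm!\,N^{2C-cm}$ for every $m$.
\end{proof}

\subsection{Computations in the hyperbolic plane}\label{s:plane}

Keeping only the contribution of the identity of $\Gamma$ in \eqref{e:d} leads to two linear operators:
\begin{align*}
\cD f(x)&=\int[G^0_w,f]_{\bb_w}dw+\int\partial_{\bb_{w,\nabla^2f(w)}}k_x(w)\,dw+\frac3{2\pi}\int\langle\nabla f,\nabla k_x\rangle,\\
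\cS\phi(x,y)&=\int[\phi_w,G^0_y]_{\bb_w}dw .
\end{align*}

\begin{lem}\label{l:coef}
Let $\Upsilon=\varphi''-\coth r\,\varphi'$ and $\mathsf c(r)=\frac34\int_0^r\cosh^{-4}(t/2)\,dt$. Then
\begin{equation}\label{e:coef}
\cD\varphi_x(x)=\int_0^\infty\big(z(1+s)\,k\varphi+k'\,\mathsf c\,\Upsilon\big)\sinh r\,dr .
\end{equation}
\end{lem}

\begin{proof}
Let $f$ be the plane wave obtained as the limit of $G^0_y/G^0(o,y)$ when $y$ tends to a boundary point. Let $e$ be the unit vector at $w$ pointing to that point, and let $v$ be trace-free. Since $\mathsf c(\infty)=1$, the limit of \eqref{e:xray} is $[G^0_w,f]_{\bb_{w,v}}=-\frac s\pi f(w)\langle ve,e\rangle$. Also $\nabla_0^2f$ is $s(s+1)f$ times the trace-free part of $e\otimes e$. Therefore
\begin{equation}\label{e:F1}
[G^0_w,f]_{\bb_{w,v}}=-\frac{\langle v,\nabla_0^2f(w)\rangle}{\pi(s+1)} .
\end{equation}
This extends to superpositions of plane waves, such as $\varphi_x$.

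By \eqref{e:boch}, $\int\langle\nabla^2k_x,\nabla_0^2\varphi_x\rangle=\frac12z(z+2)\int k\varphi$, and $z+2=(2-s)(1+s)$. So the first and third terms of $\cD\varphi_x(x)$ add up to
\[
\frac z{2\pi}\big(3-(2-s)\big)\int_\HH k\varphi=\frac{z(1+s)}{2\pi}\int_\HH k\varphi .
\]
In the second term, $\nabla_0^2\varphi_x$ is $\Upsilon$ times the trace-free part of $\partial_r\otimes\partial_r$. By \eqref{e:var}, the integrand is $k'\mathsf c\Upsilon/2\pi$.
\end{proof}

We shall use two choices of $k$. The first lives far from $x$.

\begin{lem}\label{l:large}
Let $\re\zeta\ge0$, $|\zeta|\le1.02$, $|z|\ge\delta$, and let $R$ be large. There is a kernel $k$ supported in $[R,R+1]$, with all derivatives $O(e^{-R/2})$, such that for bounded $f$
\[
\cD f(x)=f(x)+\int u(x,w)\,(\Delta-z)f(w)\,dw,\qquad|u(d)|\lesssim e^{CR}(1+|\log d|)\,e^{-2d}.
\]
\end{lem}

\begin{proof}
We have $\Upsilon=-2\coth r\,\varphi'-z\varphi$, and \eqref{e:boch} gives $\Upsilon'=-2\coth r\,\Upsilon-(z+2)\varphi'$. Integrating by parts in \eqref{e:coef}, we get
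\[
\cD\varphi_x(x)=\int k(r)\Big(z(\varphi'+s\varphi)+O\big(e^{-2r}(|\varphi|+|\varphi'|)\big)\Big)\sinh r\,dr .
\]
The function $v=\varphi'+s\varphi$ satisfies $v'=(s-1)v+(1-\coth r)\varphi'$. Hence $e^{(1-s)r}v$ converges, uniformly in $s$. By the standard asymptotics of $\varphi$, the limit is $2\Gamma(s+\frac12)/(\sqrt\pi\,\Gamma(s))$, which does not vanish. So we can achieve $\cD\varphi_x(x)=1$ with $k(r)=c_ke^{-sr}k_0(r-R)$, where $k_0$ is a fixed bump and $|c_k|\asymp1$.

Now $\cD f(x)$ is the integral of $\nabla f$ against a vector field which is invariant under rotations about $x$ and of size $O(e^{CR-(2+\re s)d})$. It therefore depends only on the circle means of $f$. Inserting \eqref{e:volt} gives the formula and the bound on $u$.
\end{proof}

The next identity expresses that the hyperbolic plane has no moduli.

\begin{lem}\label{l:cancel}
Let $s$ be near $\frac12$ and $k$ arbitrary. Let $\Omega$ be a smooth compactly supported radial kernel, or the Dirac mass on the diagonal. Then
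\[
\int\Omega(x,y)\Big(\cD\varphi_y(x)+\cS\varphi(x,y)+\kappa\int[\varphi_w,\varphi_y]_{\bb_w}dw\Big)dy=-\int\partial_{\Xi_x^0[\varphi_y]}\Omega(x,y)\,dy,
\]
the right side being $0$ for the Dirac mass.
\end{lem}

\begin{proof}
Subtracting \eqref{e:xray} at $s$ from \eqref{e:xray} at $1-s$, and using \eqref{e:sheet}, gives
\[
\partial_\bb\varphi(w,y)=[G^0_w,\varphi_y]_\bb+[\varphi_w,G^0_y]_\bb+\kappa[\varphi_w,\varphi_y]_\bb .
\]
On any surface, the vector field $\Av[\Omega\,\Xi_x[\varphi_y]]$ vanishes identically. Indeed, it is the projection of a trace-free field invariant under all isometries of $\HH$. We compute its divergence by Proposition \ref{p:div} on a sequence of surfaces whose systole tends to infinity. The terms with $\gamma\ne1$ tend to zero, and what remains is the claim.
\end{proof}

The second choice of $k$ is concentrated near $x$. For a function $\Phi(w,x,w_1,w_2)$, define
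\[
\cO[\Phi]=2\Av\Big[\big\langle\bb_w(w')\nabla_{w_1},\nabla_{w_2}\big\rangle\Phi\big|_{w_1=w_2=w'}\Big],
\]
the average being over $(x,w,w')$.

\begin{lem}\label{l:small}
There is a fixed kernel $k^\circ$, supported in $[0,1]$, for which $\ell(s):=\cD\varphi_x(x)+\cS\varphi(x,x)$ satisfies $|\ell(s)|\asymp|\zeta|$ in the range of Lemma \ref{l:large}. Moreover,
\begin{equation}\label{e:beta}
\ell(s)=-\tfrac\pi2\beta\zeta+O(|\zeta|^2),\qquad\beta:=\cO[\varphi(w,w_1)\varphi(x,w_2)]\big|_{s=1/2}\ne0 .
\end{equation}
\end{lem}

\begin{proof}
Let $k$ be an approximate identity. Since $\mathsf c\Upsilon=O(r^3)$, formula \eqref{e:coef} tends to $z(1+s)/2\pi$.

In $\cS\varphi(x,x)$ we integrate by parts twice in $w$. The Bergman kernel is divergence-free, so both derivatives fall on $\varphi_w$. On the diagonal, the contraction of $\nabla^2_{0,w}\nabla^2_{0,x}\varphi$ equals $\frac12z(z+2)$. By \eqref{e:F1}, $\cS\varphi(x,x)$ tends to $-z(2-s)/2\pi$.

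Thus $\ell(s)\to z\zeta/\pi$, locally uniformly in the holomorphic parameter $s$. By Lemma \ref{l:cancel}, $\ell(s)=-\kappa\,\cO[\varphi(w,w_1)\varphi(x,w_2)]$ near $\frac12$, so $\ell(\frac12)=0$ for every $k$. Hence $\ell(s)/\zeta\to z/\pi$ uniformly, and any sufficiently concentrated $k$ will do.
\end{proof}

\begin{rem}
The vanishing of $\ell$ at $s=\frac12$ was just obtained in two independent ways. This checks the constants in \eqref{e:d} and \eqref{e:F1}.
\end{rem}

\section{The local law}\label{s:law}

In this section we compare $G$ with $G^0$ down to the distance $N^{-2/3+\epsilon}$ from the point $1/4$, and deduce Theorem \ref{t:rigid}.

\subsection{Statement}

Fix $\epsilon>0$ smaller than a suitable absolute constant, and set
\[
M=N^{\epsilon/1000},\quad L=\epsilon^2\log N,\quad\theta=e^{-L/4},\quad R=\epsilon^3\log N,\quad\tau=\epsilon^4 .
\]
Let $p$ be an even integer of order $\epsilon^{-4}$. Then $e^{CL}\le M$, $e^{CR}\le\theta^{-1/2}$ and $N^{K\tau+C/p}\le e^{R/100}$ for all the absolute constants $C$ met below.

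We often use the following consequence of Lemma \ref{l:geo}(i). A sum over $\Gamma$ of a kernel bounded by $e^{CL-2d}$ consists of $\tO(1)$ terms with $d\le\frac1{25}\log N$, and a tail of size $O(N^{-1/30})$.

\begin{nota}
Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We split $G^0=G^<+G^>$ with $G^<=\chi(d-L)G^0$, and set
\[
P(x,y)=\sum_{\gamma}G^<(x,\gamma y),\qquad P^\circ=P-G^<,\qquad T=G-P,\qquad D=T-G^> .
\]
Thus $G=P+T=G^0+P^\circ+D$. With $d_*=K\log N$, we put
\[
\rho(d)=\frac{N^{K\tau}}{\cosh d\,\cosh\tau(d-d_*)},\qquad\|F\|_\rho^2=\Av[\rho|F|^2],
\]
\[
\Lambda=\|D\|_\rho,\qquad\mm=\frac1N\int_XD(x,x)\,dx .
\]
\end{nota}

The kernels $T$ and $D$ are smooth and symmetric, on $X\times X$ and $\HH\times\HH$ respectively. They satisfy
\begin{equation}\label{e:src}
(\Delta_x-z)T=-\sum_\gamma\mathsf e(x,\gamma y),\qquad(\Delta_x-z)D=-\sum_{\gamma\ne1}\mathsf e(x,\gamma y),
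\end{equation}
where $\mathsf e$ is radial, supported in $[L,L+1]$, and $O(e^{-L/2})$ with all its derivatives.

The weight $\rho$ is comparable to $e^{-(1-\tau)d}$ for $d\le d_*$, and has mass $O(N^{K\tau})$. By \eqref{e:circle},
\begin{equation}\label{e:rho}
\mathsf S*\rho\lesssim\rho,\qquad e^{-d}*\rho\lesssim e^{-(1-\tau)d},\qquad\mathsf A*\rho\lesssim e^{-\tau R}\rho+e^{CR}\rho\,\mathbf 1_{d\ge d_*}.
\end{equation}

Put $n=N|\zeta|^3$ and $\Lambda_0=(N|\zeta|)^{-1/2}=|\zeta|n^{-1/2}$. Our spectral domain is
\[
\cZ=\big\{z:\ \delta\le\re z\le\tfrac14,\quad n\ge N^\epsilon,\quad|\zeta|^2n^{-0.45}\le\im z\le1\big\}.
\]
It contains the vertical segment from each of its points up to the line $\im z=1$. On $\cZ$ we have $\re\zeta\asymp|\zeta|$ and $|\im s|\asymp\im z/|\zeta|\ge n^{0.05}\Lambda_0$. With $\phi_1=T/\theta$ and $\phi_2=\im T/\im s$, we define
\[
Y_1=\|\phi_1\|_\infty,\qquad Y_2=\|\phi_2\|_\infty,\qquad Y_3=\frac\Lambda{M\Lambda_0},\qquad Y_4=\frac{|\mm|}{|\zeta|\,n^{-0.6}} .
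\]

\begin{thm}[Local law]\label{t:law}
For every $b$,
\[
\PP\Big(Y_0\le\tfrac32\ \text{ and }\ \max_{z\in\cZ}\ \max_{1\le j\le4}Y_j>1\Big)=O(N^{-b}).
\]
\end{thm}

We call $X$ \emph{admissible} at $z$ if $Y_i\le2$ for $0\le i\le4$. The theorem will follow from Lemma \ref{l:expand} and the next statement.

\begin{prp}\label{p:fields}
Let $z\in\cZ$ and $1\le j\le4$. There is a real vector field $\Xi_j$ such that, at every admissible surface with $Y_j\ge\frac12$,
\[
N^{-C}\le\dv\Xi_j\le N^C\qquad\text{and}\qquad|\partial_{\Xi_j}Y_i|\le N^{-c}\dv\Xi_j\quad(0\le i\le4).
\]
\end{prp}

The $Y_i$ are locally Lipschitz, and bounds on their derivatives are meant almost everywhere. Until the end of Section \ref{s:trace}, $X$ is admissible at a point $z\in\cZ$.

\subsection{Estimates on admissible surfaces}

Let $D^*(x,y)$ be the $C^2$ norm of $D$ on $B(x,2)\times B(y,2)$. Let $\bar D(r)$ be the mean of $D$ over the pairs at distance $r$.

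\begin{lem}\label{l:apr}
\begin{enumerate}[(a)]
\item For all $x$, $\ \int_X(|T|^2+|\nabla T|^2)(x,w)\,dw\lessapprox N\Lambda_0^2$, the gradient being in either variable.
\item $D^*\lesssim\theta$, $\ \|D^*\|_\rho\lesssim\Lambda+e^{CL}N^{-1/2}$ and $\|D^*\mathbf 1_{d\ge d_*}\|_\rho\lesssim e^{CL}\Lambda_0$.
\item $\bar D-\mm\varphi$ and its derivative are $O(e^{CL+0.6r}/N)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $Y_2\le2$, we have $\im G(x,x)\lessapprox|\im s|$. Hence
\[
\int_X|G(x,w)|^2dw=\frac{\im G(x,x)}{\im z}\lessapprox\frac1{|\zeta|}=N\Lambda_0^2 .
\]
Also $\|P_x\|_2\lessapprox1$. The gradient bounds follow from \eqref{e:src} by elliptic regularity.

(b) The first two bounds follow from $Y_1\le2$, \eqref{e:src} and elliptic regularity. The source term is averaged with Lemma \ref{l:geo}(ii). For the third, Lemma \ref{l:geo}(i) shows that the periodization of $\rho\mathbf 1_{d\ge d_*}$ is $O(N^{K\tau-1})$, and we apply (a).

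(c) By Lemma \ref{l:geo}(ii), the mean of $(\Delta_x-z)D$ over the pairs at any given distance is $O(e^{CL}/N)$. Now apply \eqref{e:volt}.
\end{proof}

\begin{lem}\label{l:var}
Let $A\in\mathcal Q(X)$.
\begin{enumerate}[(a)]
\item We have $\partial_AT(x,y)=[P_x,T_y]_A+[T_x,P_y]_A+[T_x,T_y]_A+\mathcal E_A$, with
\[
\mathcal E_A\lessapprox e^{-L/2}\|A\|_1\qquad\text{and}\qquad\mathcal E_A\lesssim e^{CL}\int_{B(x,3L+4)}|A| .
\]
\item Let $\phi\in\{\phi_1,\phi_2\}$. Then $(\Delta_x-z)\phi=\tO(\theta)$ with all derivatives, and
\[
\partial_A\phi(x,y)=[P_x,\phi_y]_A+[\phi_x,P_y]_A+\tO(\theta\|A\|_1).
\]
Moreover $[P_x,\phi_y]_A\lessapprox\|A\|_2\,\phi^\dagger(x,y)$, where
\[
\phi^\dagger(x,y)^2=\theta^2+\int_{d(x,w)\le L+3}e^{-d(x,w)}|\phi(w,y)|^2dw .
\]
\item For $\bb=\bb_{w,v}$ with $|v|\le1$,
\[
\partial_{\bb^\Gamma}D(x,y)=[G^0_x,D_y]_\bb+[D_x,G^0_y]_\bb+[D_x,D_y]_\bb+O(\mathcal R_w(x,y)).
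\]
Both $\Av[\rho(x,y)\mathcal R_x(x,y)]$ and $\Av[\rho(x,y)\mathbf 1_{d(x,w)\le R+1}\mathcal R_w(x,y)]$ are $O(e^{CL}/N)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{e:var}, the formula holds with $\mathcal E_A=\sum_\gamma\varepsilon_A(x,\gamma y)$, where
\[
\varepsilon_A(x,y)=[G^<_x,G^<_y]_A-(G^<)'(d(x,y))\int_{[x,y]}A .
\]
This vanishes when $d(x,y)>2L+2$. It is bounded by $e^{CL}$ times the $C^1$ norm of $A$ on $B(x,3L+3)$; there is no logarithmic divergence as $y\to x$, because $A$ is trace-free. This proves the second bound.

If $A=\bb_{w,v}$, we subtract the identity \eqref{e:xray}. Every remaining term contains a factor $\nabla G^>=O(e^{-L/2})$. Hence $\varepsilon_A\lesssim|v|\min(e^{-L/2},e^{CL-2d(w,x)})$. The first bound follows from the reproducing formula.

(b) For $\phi_1$, divide \eqref{e:src} and (a) by $\theta$, and recall that $e^{-L/2}=\theta^2$. For $\phi_2$, subtract the identities at $s$ and $\bar s$, and divide by $s-\bar s$. The difference quotients of $\mathsf e$ and $\mathcal E_A$ obey the same bounds as before, up to logarithms. Those of $z$ and $\nabla P$ are $\tO(1)$, and they multiply $\overline T$ or $\nabla\overline T$, which are $O(\theta)$.

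For the last claim, bound $A$ and $\nabla\phi$ by their local $L^2$ norms and apply Cauchy--Schwarz on the ball $B(x,L+3)$.

(c) Expand $[G_x,G_y]_\bb$ using $G=G^0+P^\circ+D$, and apply \eqref{e:xray}. The remainder is
\[
[P^\circ_x,G_y]_\bb+[G^0_x+D_x,P^\circ_y]_\bb-\partial_{\bb^\Gamma}P^\circ(x,y)-(G^0)'(d(x,y))\int_{[x,y]}(\bb^\Gamma-\bb).
\]
Each term contains a sum $\sum_{\gamma\ne1}\omega_2(u,\gamma u')$ for two of the points involved, where $\omega_2$ has mass at most $e^{CL}$. We integrate out the other points, starting with $y$ in the first term, for which $\int\rho(x,y)|\nabla G(y,w')|\,dy\lesssim e^{CL}$. This leaves a radial weight of mass at most $e^{CL}$ on the pair $(u,u')$. Lemma \ref{l:geo}(ii) then applies, with the star on that weight in the first two terms.
\end{proof}

\begin{lem}\label{l:lip}
For $0\le i\le4$ and $A\in\mathcal Q(X)$,
\[
|\partial_AY_i|\lessapprox\min\big\{\|A\|_2+\theta\|A\|_1,\ \ Mn^{0.1}\sqrt N\Lambda_0\|A\|_2\big\}.
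\]
Moreover,
\begin{equation}\label{e:dm}
\partial_A\mm=\frac1N\int_X[T_x,T_x]_A\,dx+O\Big(\frac{e^{CL}}N\|A\|_1\Big)=O(e^{CL}\Lambda_0^2\|A\|_1).
\end{equation}
\end{lem}

\begin{proof}
Note that $\sqrt N\Lambda_0\gtrsim1$. The logarithms of $\lambda_1$, $\ell_j$ and $\mathsf t$ vary at speed $O(\|A\|_\infty)$. So $\partial_AY_0\lessapprox\|A\|_\infty\lessapprox\|A\|_2$.

For $Y_1$ and $Y_2$, the first bound is Lemma \ref{l:var}(b), since $\phi^\dagger\lessapprox1$. For the second, the terms of $\partial_A\phi$ that are quadratic in $T$ are $\tO(\sqrt N\Lambda_0\|A\|_2)$ by Lemma \ref{l:apr}(a). All the others are $O(e^{CL}\|A\|_\infty)$.

In Lemma \ref{l:var}(a), every term except $[T_x,T_y]_A$ is bounded by $e^{CL}$ times the integral of $|A|$ over balls of radius $3L+4$ about $x$ and $y$. Together with Lemma \ref{l:apr}(a), this gives \eqref{e:dm}. Both bounds for $Y_4$ follow, using $\|A\|_1\le\sqrt N\|A\|_2$ for the second.

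These local terms, and the variations of $G^>$ and $\rho$, contribute $O(e^{CL}N^{-1/2}\|A\|_2)$ to $\partial_A\Lambda$. Next, $|[T_x,T_y]_A|\le V(x)+V(y)$, where
\[
V(x)=\int_X|A(w)|\,|\nabla_wT(x,w)|^2dw .
\]
Schur's test gives $\|V\|_2\lessapprox N\Lambda_0^2\|A\|_2$. Minkowski's inequality gives $\|V\|_2\lessapprox\theta\sqrt N\Lambda_0\|A\|_1$. This term contributes $O(e^RN^{-1/2}\|V\|_2)$ to $\partial_A\Lambda$. Dividing by $M\Lambda_0$ gives the claim for $Y_3$.
\end{proof}

\subsection{The supremum bounds}

We prove Proposition \ref{p:fields} for $j=1,2$. Let $\phi=\phi_j$. Its derivatives are bounded and $\|\phi\|_\infty\ge\frac12$, so $\|\phi\|_p\gtrapprox1$. With the kernel $k$ of Lemma \ref{l:large}, we take
\[
\Xi=\iint_{X\times X}\bar\phi|\phi|^{p-2}(x,y)\ \Xi_x[\phi_y]\,dx\,dy .
\]

\emph{Step 1: the main term.} We claim that
\begin{equation}\label{e:stein1}
\mathsf d(x,y)=\phi(x,y)+\cS'(x,y)+\tO(e^{-R/12}),\qquad\cS'(x,y)=\int[\phi_w,P_y]_{\bb_w}dw .
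\end{equation}
By Lemmas \ref{l:large} and \ref{l:var}(b), $\cD\phi_y(x)=\phi(x,y)+\tO(e^{CR}\theta)$. We insert Lemma \ref{l:var}(b) into \eqref{e:d}; its error term costs $\tO(e^{R/2}\theta)$. Three differences between $\mathsf d-\cS'$ and $\cD\phi_y(x)$ remain.
\begin{itemize}
\item We must replace $P_w$ by $G^0_w$. The kernel $G^>$ costs $O(e^{R/2}\theta^2)$. Each $\gamma\ne1$ costs $O(e^{-R/2}\int_{S(x)}e^{-d(w,\gamma w)/2}dw)$, which is $\tO(e^{-R/2})$ by Lemma \ref{l:geo}(iii).
\item We must replace $B$ by $3/2\pi$. By \eqref{e:B} and Lemma \ref{l:geo}(iii), the error terms in $B$ have integral $\tO(1)$ over every annulus $S(x')$. This persists after convolution with the integrable kernel of $(\Delta+2)^{-1}$. So the cost is $\tO(e^{-R/2})$.
\item In the variation of $k_x$, each $\gamma\ne1$ costs
\[
O\Big(e^{-R/2}\int_{S(x)}\int_{[x,w]}e^{-2d(u,\gamma w)}du\,dw\Big).
\]
If $d(u,w)\le2R/3$, the integrand is at most $e^{R/3}e^{-d(w,\gamma w)/2}$. Otherwise it is $O(e^{5R/12}e^{-5d(x,\gamma w)/4})$. So the cost is $\tO(e^{-R/12})$.
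\end{itemize}
Only $\tO(1)$ elements $\gamma$ matter, and \eqref{e:stein1} follows.

\emph{Step 2: mixing.} Let $\cA(x,y)^2=\mathsf A(|\phi_y|^2)(x)$. We show that
\begin{equation}\label{e:mixp}
\|\cA\|_p+\|\cS'\|_p\le N^{-c}\|\phi\|_p .
\end{equation}
By Lemma \ref{l:apr}(a), the mean of $|\phi_y|^2$ over $X$ is $\tO(\Lambda_0^2/\theta^2)$ if $j=1$, and $\tO(\Lambda_0^2/|\im s|^2)$ if $j=2$. Both are $O(\theta^2)$. The bound on $\cA$ now follows from Lemma \ref{l:geo}(iv) with $q=p/2$.

For $\cS'$, put
\[
\phi^\circ(w)=\sup_{w'}e^{-3d(w,w')/4}|\nabla_{w'}\phi(w,w')|,\qquad f=e^{-R/2}\mathbf 1_{S(x)}\phi^\circ .
\]
Then $|\cS'(x,\cdot)|$ is bounded by a constant times the periodization of $\mathsf S*|(G^<)'|*f$. Convolution by $|(G^<)'|$ has norm $O(L^2)$ on $L^2(\HH)$, by \eqref{e:circle}. The result is supported in a ball that covers $X$ at most $\tO(1)$ times. The operator $\mathsf S$ maps $L^2(X)$ to $L^2(X)\cap L^\infty(X)$ with norm $\tO(1)$. Therefore
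\[
\|\cS'(x,\cdot)\|_p\lessapprox\|f\|_{L^2(\HH)}\lesssim\big(\mathsf A(\phi^{\circ2})(x)\big)^{1/2}.
\]
By elliptic regularity,
\[
\|\phi^\circ\|_p\lessapprox\|\phi\|_p,\qquad\Av\phi^{\circ2}\lessapprox\theta^2+\Av[e^{-3d/2}|\phi|^2].
\]
The last average is $\tO(\theta^2)$, because $T=D+G^>$ and $\Lambda\le2M\Lambda_0\le\theta\min(\theta,|\im s|)$. A second application of Lemma \ref{l:geo}(iv) proves \eqref{e:mixp}.

\emph{Step 3: conclusion.} We have
\[
\|\Xi_x[\phi_y]\|_2\lessapprox\cA(x,y),\qquad\|\Xi_x[\phi_y]\|_1\lesssim e^{R/2}.
\]
By Lemma \ref{l:var}(b), the derivative of $\bar\phi|\phi|^{p-2}(x,y)$ along $\Xi_x[\phi_y]$ is
\[
\lessapprox|\phi|^{p-2}\Big(\cA(x,y)\big(\phi^\dagger(x,y)+\phi^\dagger(y,x)\big)+\theta e^{R/2}\Big).
\]
Moreover $\|\phi^\dagger\|_p\lessapprox\|\phi\|_p$ by Schur's test. We combine Proposition \ref{p:div}, \eqref{e:stein1} and \eqref{e:mixp} with H\"older's inequality. The uniform error terms lose a factor $N^{C/p}\le e^{R/100}$, which is harmless. We obtain
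\[
\dv\Xi=\big(1+O(N^{-c})\big)\|\phi\|_p^p,\qquad\|\Xi\|_2+\theta\|\Xi\|_1\le N^{-c}\|\phi\|_p^p .
\]
By Lemma \ref{l:lip}, $\Xi_j=\re\Xi$ has the required properties.

\subsection{The mean square bound}

We now treat $j=3$, so that $\Lambda\ge M\Lambda_0/2$ and $e^{CL}/N\le N^{-c}\Lambda^2$. With the same kernel $k$, we take
\[
\Xi=\Av\big[\rho(x,y)\,\overline{D(x,y)}\ \Xi_x[D_y]\big].
\]
This time let $\cA^2=\mathsf A\mathsf S(D^{*2})$, the operators acting in the first variable. By \eqref{e:rho} and Lemma \ref{l:apr}(b),
\begin{equation}\label{e:Arho}
\|\cA\|_\rho\lesssim e^{-\tau R/2}\Lambda+e^{CL}\Lambda_0\le N^{-c}\Lambda .
\end{equation}

\emph{Step 1: the main term.} Lemmas \ref{l:large} and \ref{l:var}(c) give
\begin{equation}\label{e:stein2}
\mathsf d(x,y)=D(x,y)+\cS D(x,y)+\int[D_w,D_y]_{\bb_w}dw+\mathcal R(x,y),
\end{equation}
with $\Av[\rho|\mathcal R|]\lesssim e^{CL}/N$. Besides $\mathcal R_w$, the remainder collects the source term in \eqref{e:src}, the terms $\gamma\ne1$ in the variation of $k_x$, and \eqref{e:B}. Each of these is bounded by Lemma \ref{l:geo}(ii). The quadratic term in \eqref{e:stein2} is $O(\theta e^{CR}\cA)$.

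We claim that
\begin{equation}\label{e:SD}
\|\cS D\|_\rho\lesssim N^{-c}\Lambda+e^{CR}\big(|\mm|+e^{CL}/N\big).
\end{equation}
Here $\cS D(x,y)$ is an integral over $w\in S(x)$ and $w'\in\HH$. Put $r=d(x,y)$ and $t=d(w,w')$. Taking absolute values,
\[
|\cS D(x,y)|\lesssim\int_{S(x)}e^{-R/2-d(w,y)/2}\int e^{-3t/2}D^*(w,w')\,dw'dw .
\]
By \eqref{e:circle} and Minkowski's inequality, the root mean square of the right side over the pairs at distance $r$ is $O(Re^{-r/2}\Lambda)$. Restricting to $t\ge t_0$ gains a further factor $e^{-t_0/4}$. Choose $t_0=c'R$ with $c'$ a small absolute constant. The regions $r\ge t_0$ and $t\ge t_0$ then contribute at most $N^{-c}\Lambda$.

Now fix $r,t\le t_0$. The pair $(x,y)$ is described by a frame $v\in\Gamma\backslash\mathrm{PSL}_2(\mathbb R)$, and the pair $(w,w')$ by a frame $vh$. The radial and angular components of $\nabla_{w'}D(w,w')$ are functions of $vh$. Their means are $\bar D'(t)$ and $0$, and their root mean squares are $O(e^{Ct_0}\Lambda)$. They are integrated against functions of $h$ of size $O(e^{Ct_0-R})$, supported where $d(o,ho)\in[R,R+1]$.

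By Lemma \ref{l:geo}(iv), replacing the two components by their means costs $O(e^{Ct_0-c_0R}\Lambda)\le N^{-c}\Lambda$. The means are bounded by Lemma \ref{l:apr}(c). This proves \eqref{e:SD}. Since $Y_4\le2$, its right side is at most $N^{-c}\Lambda$.

\emph{Step 2: the variation of the weight.} We differentiate $\rho\overline D(x,y)$ along $\Xi_x[D_y]$. By Lemmas \ref{l:var}(c) and \ref{l:geo}(ii), up to $O(e^{CL}/N)$ on average, four terms appear. Each involves the non-periodized field $A=\Xi^0_x[D_y]$.
\begin{itemize}
\item The variation of $\rho$ gives $O(\rho|D|\int_{[x,y]}|A|)=O(\rho|D|\cA)$. Here we use Cauchy--Schwarz, and the fact that $\int_{[x,y]}e^{-2d(u,\cdot)}du$ is bounded in $L^2(S(x))$.
\item The term $[\overline{G^0_x},\overline{D_y}]_A$ is $O(\cA^2)$, because $\nabla G^0_x=O(e^{-R/2})$ near $S(x)$.
\item The term $[\overline{D_x},\overline{D_y}]_A$ is $O(\theta e^{CR}\cA^2)$.
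\item The term $[\overline{D_x},\overline{G^0_y}]_A$ is $O(\cA Z)$ by Cauchy--Schwarz, where
\[
Z(x,y)^2=\int_{S(x)}e^{-d(w,y)}\,\mathsf S(D_x^{*2})(w)\,dw .
\]
Integrating first in $y$ and using \eqref{e:rho} gives $\|Z\|_\rho\lesssim\Lambda$.
\end{itemize}
By \eqref{e:Arho}, all four contribute $O(N^{-c}\Lambda^2)$. With Step 1, this shows that $\dv\Xi=(1+O(N^{-c}))\Lambda^2$.

\emph{Step 3: conclusion.} We have $\|\Xi\|_1\lesssim e^{R/2}\Lambda^2$. Since $D$ is bounded and $\Pi$ is bounded on $L^\infty$, we also have $\|\Xi\|_\infty\lesssim e^{CR}/N\lesssim e^{CR}M^{-2}\Lambda^2$. Hence $\|\Xi\|_2+\theta\|\Xi\|_1\le N^{-c}\Lambda^2$. By Lemma \ref{l:lip}, we may take $\Xi_3=\re\Xi$.

\subsection{The trace bound}\label{s:trace}

For $j=4$ we use the kernel $k^\circ$ of Lemma \ref{l:small}, and the field
\[
\Xi^\circ=\frac1N\int_X\Xi_x[D_x]\,dx .
\]
It satisfies
\begin{equation}\label{e:norms}
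\|\Xi^\circ\|_2\lesssim N^{-1/2}\Lambda,\qquad\|\Xi^\circ\|_1\lesssim\Lambda,\qquad\|\Xi^\circ\|_\infty\lesssim N^{-1}.
\end{equation}

We expand its divergence as in \eqref{e:stein2}. The linear part is $\Av[\cD D_x(x)+\cS D(x,x)]$. This is an isometry-invariant linear functional of $D$, whose kernel decays like $e^{-5d/2}$. It therefore depends only on $\bar D$, and Lemma \ref{l:apr}(c) gives
\begin{equation}\label{e:self}
\dv\Xi^\circ=\ell(s)\,\mm+\cO[D(w,w_1)D(x,w_2)]+O(e^{CL}/N).
\end{equation}
The last two terms are $O(M^2\Lambda_0^2)$.

Set $\Xi_4=\re\big(\overline{\ell(s)\mm}\;\Xi^\circ\big)$. When $\frac12\le Y_4\le2$, we have $|\ell(s)\mm|^2\asymp|\zeta|^4n^{-1.2}$. By \eqref{e:self}, \eqref{e:dm} and the second bound of Lemma \ref{l:lip},
\[
\dv\Xi_4=|\ell(s)\mm|^2+O(M^2|\zeta|^4n^{-1.5}),\qquad\partial_{\Xi_4}Y_i\lessapprox M^2|\zeta|^4n^{-1.5}.
\]
Since $n\ge N^\epsilon$, this completes the proof of Proposition \ref{p:fields}.\qed

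\subsection{Proof of the local law}

Fix $z\in\cZ$. We apply Lemma \ref{l:expand} to $\Xi_j$ and $Y=\max(Y_0,\dots,Y_4,1/Y_j)$. It shows that the event
\[
\Big\{Y_0\le\tfrac32\ \text{ and }\ \tfrac23\le\max_{1\le j\le4}Y_j\le\tfrac32\Big\}
\]
has probability $O(N^{-b})$ for every $b$.

When $Y_0\le2$, the $Y_j$ are $N^C$-Lipschitz functions of $z\in\cZ$. We take a union bound over a fine net. Outside a set of probability $O(N^{-b})$, the condition $Y_0\le\frac32$ then implies that $\max_{j\ge1}Y_j$ never takes the value $1$ on $\cZ$.

It remains to check that this maximum is small on the line $\im z=1$. There $\re s\ge1.2$, so the series
\[
T=\sum_\gamma G^>(x,\gamma y),\qquad D=\sum_{\gamma\ne1}G^>(x,\gamma y)
\]
converge absolutely. Lemma \ref{l:geo}(i) gives $\|T\|_\infty\le e^{-L}$. Lemma \ref{l:geo}(ii) gives $\Lambda^2\lessapprox N^{K\tau-1}$ and $\mm\lessapprox1/N$. So $Y_1,\dots,Y_4$ are all $o(1)$ on this line. Theorem \ref{t:law} follows by continuity along vertical segments.\qed

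\subsection{Proof of Theorem \ref{t:rigid}}

Let
\[
m(z)=\frac1N\sum_j\Big(\frac1{\lambda_j-z}-\frac1{\lambda_j+2}\Big),
\]
and let $m_0(z)$ be the value of $G^0(z)-G^0(-2)$ at $r=0$. From $G=G^0+P^\circ+D$ and Lemma \ref{l:geo}(ii),
\begin{equation}\label{e:m}
m=m_0+\mm+O(e^{CL}/N).
\end{equation}
By \eqref{e:sheet}, $m_0$ is holomorphic in $\zeta$, with $m_0=m_0(\frac14)-\frac\pi4\zeta+O(|\zeta|^2)$.

Assume that $Y_0\le1$ and that the conclusion of the local law holds. Then $\lambda_1\ge\delta$. Suppose that $\lambda=\frac14-t$ is a non-zero eigenvalue, with $t\ge N^{-2/3+\epsilon}$. Put $n_0=Nt^{3/2}$ and $\eta=2t\,n_0^{-0.45}$. Both $\lambda+i\eta$ and $\lambda+2i\eta$ lie in $\cZ$.

The quantity
\[
N\eta^2\Big(\frac{\im m(\lambda+i\eta)}\eta-\frac{\im m(\lambda+2i\eta)}{2\eta}\Big)
\]
is a sum of positive terms indexed by the eigenvalues, and the term of $\lambda$ equals $\frac34$. On the other hand, $m_0'''=O(t^{-5/2})$ near $\lambda$. So by \eqref{e:m} the same quantity is
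\[
O\big(N\eta^4t^{-5/2}+N\eta\,t^{1/2}n_0^{-0.6}+e^{CL}\eta\big)=O(n_0^{-0.05}).
\]
This is a contradiction. We conclude with \eqref{e:typ}.\qed

\section{The microscopic scale}\label{s:micro}

We now evaluate the quadratic term of \eqref{e:self} when $z-\frac14$ has size $N^{-2/3}$. Put
\[
a=(\pi N/4)^{2/3}=\big(\pi^2(g-1)\big)^{2/3},\qquad\mu_j=a(\tfrac14-\lambda_j),
\]
\[
H(\xi)=-\frac Na\Big(m\big(\tfrac14-\tfrac\xi a\big)-m_0\big(\tfrac14\big)\Big).
\]
Then $H$ has the form required in Theorem \ref{t:BH}, with poles $\mu_j$. Let $\Omega_g$ be the event that an independent uniform variable in $[0,1]$ is less than $\chi(2Y_0-2)$. By \eqref{e:typ}, $\PP(\Omega_g)\to1$. On $\Omega_g$, $H(\xi)$ is bounded.

\begin{prp}[Loop equations]\label{p:loop}
There is an absolute $c_1>0$ with the following property. For every $q\ge1$ and every small enough $\epsilon>0$,
\[
\EE\big[\mathbf 1_{\Omega_g}\mathcal L_H(\xi_1,\dots,\xi_q)\big]=O(N^{-c_1}),
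\]
uniformly for $|\xi_j|\le N^\epsilon$ and $|\im\xi_j|\ge N^{-\epsilon}$.
\end{prp}

\subsection{A priori bounds}

Fix a small absolute constant $\alpha>0$, and take $\epsilon\le\alpha^4/q$. We write $O^*(b)$ for a quantity bounded by $N^{C\alpha^3}b$.

We work on the event where $Y_0\le\frac32$ and the conclusion of the local law holds. On the rest of $\{Y_0\le\frac32\}$, all quantities below are $O(N^C)$. By Theorem \ref{t:law}, that set contributes nothing to our expectations.

For $\epsilon\le t\le\alpha^3$, let
\[
\mathcal W(t)=\big\{z:\ |z-\tfrac14|\le N^{-2/3+2t},\ |\im z|\ge N^{-2/3-2t}\big\}.
\]
The point $z_0=\frac14+iN^{-2/3+\epsilon}$ lies in $\cZ$. For $z\in\mathcal W(t)$ and real $\lambda$, we have $|\lambda-z_0|\le N^{Ct}|\lambda-z|$. The proof of Lemma \ref{l:apr}(a) therefore gives
\begin{equation}\label{e:ward}
\sup_x\sum_j\frac{u_j(x)^2}{|\lambda_j-z|^2}\le N^{1/3+Ct}\qquad(z\in\mathcal W(t)).
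\end{equation}

By the resolvent identity, $T(z)-T(z_0)$ and $D(z)-D(z_0)$ are uniformly $O(N^{-1/3+Ct})$. So on $\mathcal W(t)$,
\begin{equation}\label{e:apr2}
\|T\|_\infty\lesssim\theta,\qquad\Lambda+|\mm|\le N^{-1/3+Ct},\qquad|\partial_A\mm|\le N^{-2/3+Ct}\|A\|_1 .
\end{equation}
Several earlier statements used only $Y_0\le2$ and $\|T\|_\infty\lesssim\theta$, and so remain valid here. These are the first two bounds of Lemma \ref{l:apr}(b), the first equality in \eqref{e:dm}, and \eqref{e:norms}, \eqref{e:self}, \eqref{e:m}.

From now on, $\varphi$ is the spherical function at $s=\frac12$.

\subsection{A Wick formula}

Let $F,F'$ be two kernels of the form $N^{-1/3}G(z)G(z')$, with $z,z'\in\mathcal W(\alpha^3)$. The product is that of operators. Put
\[
\nu_1=N^{-2}\Tr F\,\Tr F',\qquad\nu_2=N^{-2}\Tr(FF').
\]
Let $\Omega(x,y,x',y')$ be a smooth isometry-invariant kernel with $C^1$ norm $O(1)$. Assume it is supported on quadruples of diameter at most $r_0=\alpha^2\log N$. Define
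\[
W_y=\Av[\Omega\,\varphi(x,y)\varphi(x',y')],\qquad W_{x'}=\Av[\Omega\,\varphi(x,x')\varphi(y,y')],
\]
and similarly $W_{y'}$, in which $x$ is paired with $y'$.

\begin{lem}\label{l:wick}
There is a vector field $\Xi$ with $\|\Xi\|_\infty\le N^{-1+C\alpha}$ and
\[
\dv\Xi=\Av[\Omega\,F(x,y)F'(x',y')]-\nu_1W_y-\nu_2(W_{x'}+W_{y'})+O(N^{-\alpha^2}).
\]
\end{lem}

\begin{proof}
In this proof $R=\alpha\log N$, the operators $\cD$ and $\cS$ are taken at $s=\frac12$, and $k$ is given by Lemma \ref{l:large}. We set
\[
\Xi=\Av\big[\Omega\,F'(x',y')\,\Xi_x[F_y]\big].
\]

\emph{Step 1: properties of $F$.} Write $F=\sum_jf_j\,u_j\otimes u_j$, and likewise for $F'$. By \eqref{e:ward} and Cauchy--Schwarz,
\begin{equation}\label{e:f}
\sum_j|f_j|u_j(x)^2=O^*(1),\qquad\frac1N\sum_j|f_j|\min\big(1,|\lambda_j-\tfrac14|\big)=O^*(N^{-1/6}).
\end{equation}
Also $\max_j|f_j|=O^*(N)$. The first bound shows that $F=O^*(1)$, which gives the estimate on $\|\Xi\|_\infty$.

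The kernel $(\Delta_x-\frac14)F=N^{-1/3}G(z')+(z-\frac14)F$ is $O^*(N^{-1/3})$ in local $L^4$ norms. Hence $\nabla F=O^*(1)$. Finally,
\[
\partial_AF(x,y)=[G(z)_x,F_y]_A+[F_x,G(z')_y]_A .
\]
By \eqref{e:apr2} and Lemma \ref{l:geo}(ii), the gradient of $G(z)-G^0|_{1/2}$ has average $O^*(N^{-1/3})$ against the weight $e^{-2d}$.

\emph{Step 2: the divergence.} We apply Proposition \ref{p:div} and Lemma \ref{l:large}. We replace each resolvent by $G^0|_{1/2}$, and discard the terms $\gamma\ne1$ with Lemma \ref{l:geo}(ii). The field $\Xi^0_x[F_y]$ is $O^*(e^{2r_0-3R/2})$ on $B(x,r_0)$, so the variation of $\Omega$ is negligible. We get
\[
\dv\Xi=\Av[\Omega FF']+I_y+I_{x'}+I_{y'}+O^*\big(e^{CR}N^{-1/3}+e^{Cr_0-R}\big),
\]
where
\[
I_u=\Av\Big[\Omega\int[\Phi^u_w,G^0_u]_{\bb_w}dw\Big].
\]
Here $\Phi^u(w,w')$ is obtained from $F(x,y)F'(x',y')$ by replacing $x$ with $w$ and $u$ with $w'$.

\emph{Step 3: mixing.} We treat $I_{x'}$, for which
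\[
\Phi^{x'}=F(w,y)F'(w',y')=\sum_{i,j}f_if'_j\ u_i(w)u_j(w')\ u_i(y)u_j(y').
\]
Insert a smooth cutoff to $d(w,w')\le t_0=c'R$, with $c'$ a small absolute constant. This costs $O^*(e^{Cr_0-t_0/2})$. Integrate by parts to remove the gradient from $\Phi^{x'}$, then integrate out $x$ and $x'$. The resulting invariant kernel is $O(e^{Ct_0-R})$, and is supported where $|d(y,w)-R|\le r_0+1$.

For fixed distances $d(w,w')$ and $d(y,y')$, the two pairs are described by frames. Over the frames, $u_i(w)u_j(w')$ has mean $\delta_{ij}N^{-1}\varphi_{\lambda_i}(w,w')$, where $\varphi_\lambda$ is the spherical function of eigenvalue $\lambda$. The same holds for $u_i(y)u_j(y')$.

We replace both products by their means. By Lemma \ref{l:geo}(iv), Cauchy--Schwarz in $(i,j)$ and the first bound of \eqref{e:f}, this costs $O^*(e^{Ct_0-c_0R})$. Next,
\[
|\varphi_\lambda(r)-\varphi(r)|\lesssim(1+r)^2\min\big(1,|\lambda-\tfrac14|\big).
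\]
So by \eqref{e:f}, replacing $\varphi_{\lambda_i}$ by $\varphi$ costs $O^*(e^{Ct_0}N^{-1/6})$.

We have thus replaced $\Phi^{x'}$ by $\nu_2\,\varphi(w,w')\varphi(y,y')$. Removing the cutoff,
\[
I_{x'}=\nu_2\Av[\Omega\ \cS\varphi(x,x')\,\varphi(y,y')]+O(N^{-\alpha^2}),
\]
provided $\alpha$ is small enough.

Integrating out $y$ and $y'$ produces a radial kernel in $(x,x')$, to which we apply Lemma \ref{l:cancel}. Here $\kappa=0$, $\cD\varphi_{x'}(x)=\varphi(x,x')$, and the right side of that lemma is $O(e^{Cr_0-R})$. Hence $I_{x'}=-\nu_2W_{x'}+O(N^{-\alpha^2})$.

The term $I_{y'}$ is identical. For $I_y$ the two products are $u_i(w)u_i(w')$ and $u_j(x')u_j(y')$, and the same argument gives $-\nu_1W_y$.
\end{proof}

\subsection{Proof of the loop equations}

The points $z_j=\frac14-\xi_j/a$ lie in $\mathcal W(\epsilon)$. Let
\[
\widetilde H=-\frac Na\Big(\mm-\frac\pi4\zeta\Big),\qquad\Psi=\chi(2Y_0-2)\prod_{j\ge2}\widetilde H(\xi_j).
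\]
By \eqref{e:m} and \eqref{e:apr2}, $H=\widetilde H+O(N^{-1/4})$ and $|\widetilde H|\le N^{C\epsilon}$.

We write $U\equiv V$ if $\EE[\Psi(U-V)]=O(N^{-\alpha^3/5})$, and if the same holds when one factor $\widetilde H(\xi_j)$ is removed from $\Psi$. By \eqref{e:apr2}, the field of Lemma \ref{l:wick} satisfies $\partial_\Xi\Psi=O(N^{-1/4})$. So $\dv\Xi\equiv0$ by \eqref{e:ibp}.

Let $\Xi^\circ$ be the field of Section \ref{s:trace} at $z=z_1$. Let $U=T(z_j)\circ T(z_j)$, the operator square. By \eqref{e:dm} and \eqref{e:norms},
\begin{equation}\label{e:cross}
\partial_{\Xi^\circ}\mm(z_j)=\frac1N\,\cO[D(w,x)\,U(w_1,w_2)]+O^*(N^{-4/3}).
\end{equation}
We claim that, with $D$ and $\mm$ taken at $z_1$,
\begin{align}
N^{2/3}\cO[D(w,w_1)D(x,w_2)]&\equiv N^{2/3}\beta\big(\mm^2+N^{-2}\Tr G(z_1)^2\big),\label{e:B1}\\
\cO[D(w,x)\,U(w_1,w_2)]&\equiv2\beta N^{-2}\Tr\big(G(z_1)G(z_j)^2\big).\label{e:B2}
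\end{align}

\emph{Step 1: regularization.} We cut off $\cO$ smoothly to $d(w,w')\le r_0/2$. In both left sides this costs $O^*(e^{-r_0/8})$.

Next we convolve each of the four variables with a fixed radial bump, normalized to act as the identity on eigenfunctions of eigenvalue $\frac14$. By \eqref{e:volt} and \eqref{e:src}, this changes $D$ and its derivatives by $O^*(N^{-1/2})$ in the norm $\|\cdot\|_\rho$. Since $(\Delta-z_j)U=O(e^{CL})$ with all derivatives, it changes $U$ by $O^*(1)$ in $C^2$. These errors are negligible, as $D$ has size $N^{-1/3}$ and $U$ has size $N^{1/3}$.

The functional $\cO$ has now become $\Av[\Omega\ \cdot\ ]$, with $\Omega$ as in Lemma \ref{l:wick}.

\emph{Step 2: reduction to Lemma \ref{l:wick}.} We have $U=G(z_j)^2+O(e^{CL})$. Let $z_*=\frac14+iN^{-2/3+\alpha^3}$, which lies in $\cZ$, and let $\vartheta=m_0(z_1)-m_0(z_*)$. By \eqref{e:sheet},
\[
D(z_1)=\big(G(z_1)-G(z_*)\big)-\vartheta\varphi+\big(D(z_*)+P^\circ(z_*)-P^\circ(z_1)\big)+O^*(N^{-2/3}).
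\]
By the local law at $z_*$ and Lemma \ref{l:geo}(ii), the second bracket has $\rho$-norm at most $N^{-1/3-\alpha^3/4+C\epsilon}$. The same bound holds for $|\mm(z_*)|$ and for $N^{-1}\|G(z_*)\|_2$. Since $\Lambda(z_1)\le N^{-1/3+C\epsilon}$, that bracket can be dropped.

Both $N^{1/3}(G(z_1)-G(z_*))$ and $N^{-1/3}G(z_j)^2$ are $O^*(1)$ multiples of kernels covered by Lemma \ref{l:wick}.

A term of the form $\Av[\Omega\,\varphi F']$ depends only on the circle means of $F'$. By \eqref{e:f}, these equal $N^{-1}\Tr F'\cdot\varphi(r)$ up to $O^*((1+r)^2N^{-1/6})$. So subtracting $\vartheta\varphi$ leaves $\nu_2$ unchanged. In $\nu_1$, it replaces $N^{-1}\Tr(G(z_1)-G(z_*))$ by
\[
m(z_1)-m(z_*)-\vartheta=\mm(z_1)-\mm(z_*)+O(e^{CL}/N).
\]
By the bounds above, $\mm(z_*)$ can be dropped from $\nu_1$, and $G(z_*)$ from $\nu_2$.

\emph{Step 3: the three pairings.} We have $\cO[\varphi(w,x)\varphi(w_1,w_2)]=0$. Indeed, $\nabla_{w_1}\nabla_{w_2}\varphi$ is a multiple of the metric on the diagonal, while $\bb_w$ is trace-free. The other two pairings both give $\beta$, by symmetry in $w_1,w_2$.

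In \eqref{e:B1}, the vanishing pairing is one of the two that carry $\nu_2$. In \eqref{e:B2}, it is the one that carries $\nu_1$. This proves both claims.

\emph{Step 4: conclusion.} We have $\zeta^2=\xi_1/a$ and $a^3=\pi^2N^2/16$. Hence
\[
\mm^2-\frac\pi2\zeta\mm=\frac{a^2}{N^2}\big(\widetilde H(\xi_1)^2-\xi_1\big),\qquad\Tr G(z_1)^2=a^2H'(\xi_1),
\]
\[
\Tr\big(G(z_1)G(z_j)^2\big)=-a^3\,\partial_{\xi_j}\frac{H(\xi_1)-H(\xi_j)}{\xi_1-\xi_j}.
\]
So \eqref{e:self}, \eqref{e:beta} and \eqref{e:B1} give
\[
\frac{N^2}{\beta a^2}\dv\Xi^\circ\equiv H'(\xi_1)+H(\xi_1)^2-\xi_1 .
\]
Similarly, \eqref{e:cross} and \eqref{e:B2} give
\[
\frac{N^2}{\beta a^2}\,\partial_{\Xi^\circ}\widetilde H(\xi_j)\equiv2\,\partial_{\xi_j}\frac{H(\xi_1)-H(\xi_j)}{\xi_1-\xi_j}.
\]
Finally $\partial_{\Xi^\circ}Y_0\lessapprox1/N$ by \eqref{e:norms}, so the derivative of the cutoff is negligible. Applying \eqref{e:ibp} to $\Psi$ and $\Xi^\circ$ proves Proposition \ref{p:loop}, with $c_1=\alpha^3/5$.\qed

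\subsection{Proof of Theorem \ref{t:main}}\label{s:end}

By Proposition \ref{p:loop} and Theorem \ref{t:BH}, the process $\sum_j\delta_{\mu_j}$ converges vaguely in distribution to the $\mathrm{Airy}_1$ process. The point $\mu_0=a/4$ escapes to infinity. It remains to show that $\mu_1$ does not, that is,
\begin{equation}\label{e:tight}
\lim_{t_0\to\infty}\ \limsup_{g\to\infty}\ \PP(\mu_1\ge t_0)=0 .
\end{equation}
Fix a small $\epsilon$. By Theorem \ref{t:rigid}, $\mu_1\le N^\epsilon/2$ with probability tending to one.

Let $t$ be an integer in $[t_0-1,N^\epsilon/2]$, and put
\[
\xi=t+i,\qquad V=H(\xi)^2-\xi,\qquad I=\im H(\xi)=\sum_j|\mu_j-\xi|^{-2}.
\]
Both $|H'(\xi)|$ and $\big|\partial_{\xi'}\frac{H(\xi)-H(\xi')}{\xi-\xi'}\big|$, for $\xi'\in\{\xi,\bar\xi\}$, are at most $I$. One of the two square roots of $\xi$ lies within $|V|/\sqrt t$ of $H(\xi)$. Therefore
\[
I\le\frac{1+|V|}{\sqrt t},\qquad|H(\xi)|\le2\sqrt t+\frac{|V|}{\sqrt t}.
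\]

Now $V\overline V^2$ is a polynomial of degree $6$ in $H(\xi)$ and $H(\bar\xi)$, with coefficients $O(N^{C\epsilon})$. We apply Proposition \ref{p:loop} to each of its monomials. Writing $\EE'$ for the expectation restricted to $\Omega_g$, we get
\[
\EE'|V|^4\lesssim1+\EE'\big[I|V|^3+I\,|H(\xi)|\,|V|^2\big]\lesssim t^{-1/2}\,\EE'(1+|V|)^4+\EE'(1+|V|)^3+1 .
\]
For $t_0$ large, this implies $\EE'|V|^4\lesssim1$.

If some $\mu_j$ lies in $[t,t+1]$, then $I\ge\frac12$, and so $|V|\gtrsim\sqrt t$. On $\Omega_g$, this has probability $O(t^{-2})$. Summing over $t$ proves \eqref{e:tight}.

The $\mathrm{Airy}_1$ process has infinitely many points and a largest one. So vague convergence and \eqref{e:tight} give the joint convergence of $\mu_1,\dots,\mu_k$. Since $a\sim(\pi^2g)^{2/3}$, Theorem \ref{t:main} follows. The corollary follows because $F_1$ is continuous.\qed

\end{document}
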